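\documentclass[11pt,a4paper,twoside,reqno]{amsart}

\usepackage{amsmath,amssymb,enumerate}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\RP}{{\mathbb RP}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\id}{{\rm id}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\sign}{{\rm sign}}
\newcommand{\cf}{{\it cf.}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Exotic spheres and Zoll metrics]{Exotic spheres without Zoll metrics and disconnected spaces of Zoll metrics}
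\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an odd-dimensional homotopy sphere carrying a Zoll metric, Riemannian or Finsler, has order dividing eight in the Kervaire--Milnor group.
In dimension seven, $26$ of the $27$ oriented exotic spheres, among them the Gromoll--Meyer sphere, carry no Zoll Riemannian metric.
The argument also applies to families.
It shows that the space of Zoll metrics on~$S^9$ is disconnected and that the number of components on~$S^n$ is unbounded as $n$ grows.
This answers a question of Sabourau in the negative, in both the Riemannian and the Finsler settings.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian or Finsler metric on a closed manifold is called \emph{Zoll} if its geodesics are all simple, closed and of equal length.
The compact rank one symmetric spaces are the basic examples, and spheres of every dimension at least two carry many other Zoll metrics, \cf~\cite[\S4]{besse}.
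Our Finsler metrics are quadratically convex, but they are not assumed to be reversible.

\medskip

By the Bott--Samelson theorem, a Zoll manifold has the cohomology ring of a compact rank one symmetric space, \cf~\cite[Theorem~7.23]{besse}.
In particular, a simply connected Zoll manifold of odd dimension is a homotopy sphere.
It is conjectured that every Zoll manifold is diffeomorphic to its model, see the introduction of~\cite{martins} for the state of this problem.
For Blaschke spheres, this follows from the theorem of Berger, Kazdan, Weinstein and Yang, \cf~\cite[Appendix~D]{besse}, but the geodesics of a general Zoll sphere do not refocus at an antipodal point.
In the opposite direction, B\'erard-Bergery~\cite{BB} found exotic spheres on which all the geodesics through one point are closed, and Dur\'an~\cite{duran} constructed a pointed Wiedersehen metric on the Gromoll--Meyer sphere.
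To our knowledge, no exotic sphere has been shown to admit no Zoll metric.

\medskip

A second problem concerns the space of all Zoll metrics on a given manifold.
Sabourau~\cite{sab} proved that the reversible Zoll Finsler metrics on the projective plane form a contractible space, and he asked whether the space of Zoll metrics is connected on every closed manifold.
For Riemannian metrics on the two-sphere, this goes back to~\cite[Question~200]{berger}.
We are thus led to two questions:

\medskip

\noindent \emph{Which homotopy spheres carry a Zoll metric? Can two Zoll metrics on the same manifold always be joined by a path of Zoll metrics?}

\medskip

Denote by~$\Theta_n$ the finite abelian group of oriented homotopy $n$-spheres, and by~$bP_{n+1}$ the subgroup of those which bound a parallelizable manifold.
Our first result settles the conjecture for simply connected manifolds of odd dimension, up to elements of order dividing eight.

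\begin{theorem} \label{theo:exotic}
Let $M$ be a homotopy sphere of odd dimension $n \geq 5$ with a Zoll Finsler metric.
Then, in the group~$\Theta_n$,
\[
4\,[M]=0 \ \mbox{ if } n \equiv 3 \bmod 4, \qquad 8\,[M]=0 \ \mbox{ if } n \equiv 1 \bmod 4.
\]

Furthermore, if the metric is reversible and $[M] \in bP_{n+1}$, then $M \# M$ is diffeomorphic to~$S^n$.
\end{theorem}

The group~$bP_{4j}$ is cyclic of order at least $2^{2j-2}(2^{2j-1}-1)$ for $j \geq 2$.
Moreover, $\Theta_7=bP_8=\Z_{28}$, $\Theta_{11}=bP_{12}=\Z_{992}$ and $\Theta_{13}=\Z_3$, \cf~\cite{KM}, and the Gromoll--Meyer sphere generates~$\Theta_7$.
Hence the following consequence.

\begin{corollary}
In every dimension $4j-1 \geq 7$, there are exotic spheres with no Zoll Finsler metric, for instance the Gromoll--Meyer sphere.
At most one of the $27$ oriented exotic $7$-spheres, and at most one of the $991$ oriented exotic $11$-spheres, carries a Zoll Riemannian metric.
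Every simply connected Zoll Riemannian $13$-manifold is diffeomorphic to~$S^{13}$.
\end{corollary}

The answer to the second question is negative, already on spheres.
In the next statement, $\ZZ(M)$ may stand for the space of Zoll Riemannian metrics, of reversible Zoll Finsler metrics, or of all Zoll Finsler metrics on~$M$.
The geodesic length is fixed, equal to that of the round metric~$g_0$, and the topology is the $C^\infty$-topology.

\begin{theorem} \label{theo:components}
Let $n \geq 5$ be odd.
\begin{enumerate}
\item The space~$\ZZ(S^n)$ has at least $|4\,\Theta_{n+1}|$ connected components, and $\ZZ(\RP^n)$ has at least $|8\,\Theta_{n+1}|$. \label{z1}
\item For every odd prime~$p$, both spaces have at least $p$ connected components when $n=2p^2-2p-3$.
In particular, $\ZZ(S^9)$ and~$\ZZ(\RP^9)$ are disconnected. \label{z2}
\item If $n \geq 9$ and $n \equiv 1 \bmod 4$, then $\pi_1(\ZZ(S^n),g_0)$ has at least $|4\,\Theta_{n+2}|$ elements, and so is nontrivial. \label{z3}
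\end{enumerate}
\end{theorem}

As in Hitchin's work on positive scalar curvature~\cite{hitchin}, these components contain pull-backs of~$g_0$ by exotic diffeomorphisms.
For Riemannian metrics on~$\RP^n$, disconnectedness also follows from the fact that all Zoll metrics are round.
No such rigidity is available on spheres or in the Finsler case, \cf~\cite[Appendix]{sab}.

\medskip

Both theorems derive from the following result.
It deals with a family of homotopy $n$-spheres over a point ($k=0$) or over~$S^k$, whose total space differs from the standard one by connected sum with a homotopy sphere, \cf~Definition~\ref{def:family}.

\begin{theorem} \label{theo:family}
Let $n \geq 5$ be odd and $0 \leq k \leq n-4$.
Let $E$ be a $k$-parameter family of homotopy $n$-spheres twisted by $\Sigma \in \Theta_{n+k}$.
Suppose that the fibers of~$E$ carry Zoll Finsler metrics of geodesic length~$2\pi$ depending smoothly on the parameter.
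Then $4\Sigma$ bounds a parallelizable manifold.

Furthermore, if $n+k \equiv 3 \bmod 4$, this manifold can be chosen with zero signature.
\end{theorem}

Let us describe the proof for a single Zoll sphere~$M$.
The geodesic segments shorter than the period form a manifold, which maps properly to the space of pairs of distinct points of~$M$.
This space of pairs contains a copy of~$M \# M$, made of the pairs starting or ending at a given point.
It also contains copies of~$M$ close to the diagonal.
The segments lying over~$M \# M$ form a standard $S^{n-1} \times S^1$, while each copy of~$M$ near the diagonal lifts to two copies.
Lifting a cobordism between $M \# M$ and $M \sqcup M$, we obtain a stably parallelizable cobordism~$Z$ between $S^{n-1} \times S^1$ and four copies of~$M$, \cf~Section~\ref{sec:segments}.

This says nothing yet about the spheres of~$bP_{n+1}$, hence nothing in dimension seven.
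To reach them, we use the variational origin of geodesics.
The manifold~$Z$ is the fiberwise critical set of a family of functions on broken geodesics.
By Morse theory and Poincar\'e duality, this forces its signature to vanish, \cf~Sections~\ref{sec:signature} and~\ref{sec:broken}.

\medskip

The closest earlier results come from symplectic topology.
Abouzaid~\cite{abouzaid} and Ekholm, Kragh and Smith~\cite{EKS} restricted the smooth type of Lagrangian homotopy spheres in~$T^*S^n$ by constructing parallelizable coboundaries.
See~\cite{AACK,AG} for an approach through generating functions, and~\cite{DRE} for applications to Dehn twists.
These restrictions hold modulo~$bP_{n+1}$.
Our signature computation uses the duality for the difference function of a generating family due to Fuchs and Rutherford~\cite{FR} and Sabloff and Traynor~\cite{ST}.
It is also close in spirit to the desuspension invariant of Browder and Livesay~\cite{BL}.

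\medskip

Several cases remain open.
Our method gives no information in even dimension, so it leaves Berger's question on the two-sphere untouched.
We do not know whether the element of order two in~$\Theta_7$ carries a Zoll metric, nor whether the quotient of~$\ZZ(S^n)$ by the diffeomorphism group can be disconnected.

\section{Preliminaries}

In this section, we fix the notation for Finsler geodesics and collect the facts about homotopy spheres used in the sequel.

\begin{definition}
A \emph{Finsler metric} on a closed manifold~$M$ is a function $F:TM \to [0,\infty)$ which is positively homogeneous of degree one, smooth and positive off the zero section, and such that $F^2$ has positive definite Hessian on each $T_xM \setminus \{0\}$.
It is \emph{reversible} if $F(-v)=F(v)$.

We denote by~$d$ the associated distance, which need not be symmetric, and by~$\gamma_v$ the unit speed geodesic with initial vector~$v$.
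The Legendre transform~$\LL$ is a diffeomorphism from unit vectors to unit covectors.
A Zoll metric of geodesic length~$2\pi$ is one for which every~$\gamma_v$ is $2\pi$-periodic and injective on~$[0,2\pi)$.
\end{definition}

The Morse theory of geodesics with fixed endpoints~\cite{milnor} holds for Finsler metrics, \cf~\cite{CJM}.
In particular, the index of a geodesic segment is the number of its interior conjugate points counted with multiplicity, and the Morse relations hold between nonconjugate points.

\medskip

Denote by~$\Diff_\partial(D^n)$ the group of diffeomorphisms of a disk $D^n \subset S^n$ which are the identity near the boundary, extended by the identity to~$S^n$.
For $k \geq 1$, a class $\phi \in \pi_{k-1}\Diff_\partial(D^n)$ is represented by a smooth family $(\phi_s)_{s \in D^{k-1}}$ which is trivial near~$\partial D^{k-1}$.
The map $(s,y) \mapsto (s,\phi_s(y))$ extends by the identity to a diffeomorphism of~$S^{n+k-1}$.
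Gluing two disks by this diffeomorphism gives a homotopy sphere $\Sigma_\phi \in \Theta_{n+k}$.

\begin{theorem}[\cite{cerf}, \cite{KM}, \cite{smale}, \cite{toda}] \label{theo:KM}
Let $m,n \geq 5$.
\begin{enumerate}
\item Every homotopy $m$-sphere is stably parallelizable. It admits a homeomorphism to~$S^m$ which is a diffeomorphism off one point. \label{k1}
\item The group~$bP_{m+1}$ is trivial if $m$ is even, and has order at most two if $m \equiv 1 \bmod 4$. \label{k2}
\item If $m \equiv 3 \bmod 4$, a homotopy $m$-sphere bounding a parallelizable manifold of signature zero is diffeomorphic to~$S^m$. \label{k3}
\item The homomorphism $\pi_{k-1}\Diff_\partial(D^n) \to \Theta_{n+k}$ taking~$\phi$ to~$\Sigma_\phi$ is onto for $k=1$ and $k=2$. \label{k4}
\item For every odd prime~$p$, the group~$\Theta_{2p^2-2p-2}$ contains an element of order~$p$. \label{k5}
\end{enumerate}
\end{theorem}

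The element in~\eqref{k5} corresponds to Toda's class~$\beta_1$ in the stable homotopy groups of spheres.

\begin{definition} \label{def:family}
Let $A$ be a point if $k=0$, and $A=S^k$ if $k \geq 1$.
A \emph{$k$-parameter family of homotopy $n$-spheres twisted by~$\Sigma$} is the following smooth bundle $E \to A$.
If $k=0$, then $E=\Sigma$.
If $k \geq 1$, then $E$ is the $S^n$-bundle with clutching class $\phi \in \pi_{k-1}\Diff_\partial(D^n)$, and $\Sigma=\Sigma_\phi$.
\end{definition}

For $k \geq 1$, the manifold~$E$ is obtained by cutting $A \times S^n$ along $D^{k-1} \times D^n$ and regluing by the diffeomorphism above.
Thus, in all cases and with suitable orientations,
\begin{equation} \label{eq:E}
E \simeq (A \times S^n) \# \Sigma.
\end{equation}
In particular, the tangent bundle and the vertical tangent bundle of~$E$ are stably trivial.

By Theorem~\ref{theo:KM}.\eqref{k1} for $k=0$, and by the Alexander trick for $k \geq 1$, there is a fiberwise homeomorphism
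\begin{equation} \label{eq:triv}
E \to A \times S^n
\end{equation}
which is a diffeomorphism over $A \times U$ for some open ball $U \subset S^n$.
We identify~$U$ with~$\R^n$, and we denote by~$x$ the origin of this chart in each fiber of~$E$.

\section{Cobordisms of geodesic segments} \label{sec:segments}

In this section, we construct the cobordism underlying Theorem~\ref{theo:family}.
We keep the assumptions of this theorem.

\medskip

Let $SE$ be the bundle of unit vectors tangent to the fibers of~$E$.
Consider the space of geodesic segments and the space of pairs of distinct points
\[
\G = SE \times (0,2\pi), \qquad \CC = \{ (p,q) \in E \times_A E \mid p \neq q \}.
\]
Both are connected stably parallelizable manifolds of dimension $2n+k$.
Since the geodesics are simple, the \emph{endpoint map}
\[
e:\G \to \CC, \qquad e(v,t)=(\gamma_v(0),\gamma_v(t))
\]
is well defined.
It is onto, and its two components $\G \to E$ are submersions.
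It is also proper, since $e(v,t)$ tends to the diagonal uniformly as $t$ tends to $0$ or~$2\pi$.

\medskip

The index computation in the next lemma is the classical argument of Bott and Samelson.

\begin{lemma} \label{lem:diagonal}
The map~$e$ is a trivial double covering over a punctured neighborhood $\NN \subset \CC$ of the diagonal.
The two preimages of a pair in~$\NN$ are a \emph{short} segment, of length close to~$0$ and index~$0$, and a \emph{long} segment, of length close to~$2\pi$ and index $n-1$.
\end{lemma}

\begin{proof}
For $\delta$ small, the map $(v,t) \mapsto (\gamma_v(0),\gamma_v(t))$ is a diffeomorphism from each of $SE \times (0,\delta)$ and $SE \times (-\delta,0)$ onto a punctured neighborhood of the diagonal.
The image of $SE \times [\delta,2\pi-\delta]$ is a compact subset of~$\CC$.
By periodicity, the first assertion follows.

The Jacobi fields obtained by varying the initial unit vector of a geodesic are $2\pi$-periodic.
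Hence, the conjugate times are periodic, and $2\pi$ is a conjugate time of multiplicity $n-1$.
There is none in $(0,\delta)$ or in $(2\pi-\delta,2\pi)$.
The long segments form a connected family of nondegenerate geodesics, so they have a common index~$\lambda$.
This is the number of conjugate times in~$(0,2\pi)$ along any geodesic.

The geodesics joining a pair in~$\NN$ are the short and the long segments, extended by whole periods.
Their indices are
\[
0, \quad \lambda, \quad \lambda+n-1, \quad 2\lambda+n-1, \quad \dots
\]
Since $n-1 \geq 2$, the Morse relations show that the reduced homology of the path space first appears in degree~$\lambda$.
This path space is homotopy equivalent to~$\Omega S^n$.
Therefore, $\lambda=n-1$.
\end{proof}

We now define a closed submanifold~$B$ of~$\CC$.
Fix $\varepsilon>0$ small, and let $E^\circ$ be the complement of $A \times \{ |y| < \varepsilon \}$ in~$E$.
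Choose a smooth embedded arc $\theta \mapsto (a(\theta),b(\theta))$ in $[0,1]^2 \setminus \{0\}$ from $(0,1)$ to~$(1,0)$ which runs along the axes near its ends.
Set
\begin{align*}
B_1 & = \{ (x,q) \mid q \in E^\circ \}, \qquad B_2 = \{ (p,x) \mid p \in E^\circ \}, \\
B_0 & = A \times \{ (-\varepsilon \, a(\theta) \, u, \, \varepsilon \, b(\theta) \, u) \mid \theta \in [0,1], \ u \in S^{n-1} \}
\end{align*}
and $B=B_1 \cup B_0 \cup B_2$.
For $\varepsilon$ small enough, the neck~$B_0$ lies in~$\NN$.

The neck joins the boundaries of two copies of~$E^\circ$ through the map $u \mapsto -u$.
Since $n$ is odd, this map reverses the orientation of~$S^{n-1}$.
Thus, $B$ is the fiberwise connected sum of two copies of~$E$ with the \emph{same} orientation.

\begin{lemma} \label{lem:B}
The map~$e$ is transverse to~$B$.
For $\varepsilon$ small enough, $e^{-1}(B)$ is diffeomorphic to $A \times S^{n-1} \times S^1$.
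\end{lemma}

\begin{proof}
Transversality holds along $B_1$ and~$B_2$ because the two components of~$e$ are submersions.
It holds along~$B_0$ by Lemma~\ref{lem:diagonal}.

Identify the unit vectors based at~$x$ with $A \times S^{n-1}$ by radial projection.
For $\varepsilon$ small, every closed geodesic~$\gamma_v$ through~$x$ meets the ball $\{ |y| \leq \varepsilon \}$ along a single arc.
It leaves this ball transversally at a point~$\varepsilon g_+(v)$ and enters it transversally at a point~$\varepsilon g_-(v)$.
In the chart~$U$, the map $(v,t) \mapsto \gamma_v(t)/t$ is smooth across $t=0$, where it equals~$v$.
It follows that the self-maps~$g_\pm$ of $A \times S^{n-1}$ converge to~$\pm \id$ in the $C^1$-topology as $\varepsilon$ tends to zero, where $-\id$ is the fiberwise antipodal map.

The manifold~$e^{-1}(B)$ is made of four copies of $A \times S^{n-1} \times [0,1]$:
\begin{itemize}
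\item the set~$e^{-1}(B_1)$, parametrized by the initial vector~$v$ and the length;
\item the set~$e^{-1}(B_2)$, parametrized by the final vector~$w$ and the length;
\item the short and the long sheets over~$B_0$, parametrized as~$B_0$.
\end{itemize}
The short sheet is attached through the relations $u=g_+(v)=-g_-(w)$, and the long one through $u=g_-(v)=-g_+(w)$.
Hence, $e^{-1}(B)$ is the mapping torus of a diffeomorphism of $A \times S^{n-1}$ which is $C^1$-close to the identity.
Such a diffeomorphism is isotopic to the identity.
\end{proof}

Let $Y$ be the trace of the fiberwise connected sum.
That is, $Y$ is obtained by joining two copies of $E \times [0,1]$ with $A \times D^n \times [0,1]$.
Its oriented boundary is
\[
\partial Y = B \sqcup -E_1 \sqcup -E_2
\]
where $E_1$ and~$E_2$ are copies of~$E$.
The manifold~$Y$ is stably parallelizable.
Indeed, stable framings of the two copies of $E \times [0,1]$ differ along the joining piece by a map $A \to SO$, and this map extends to~$E$ through the projection $E \to A$.
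Through~\eqref{eq:triv}, we also have a homeomorphism
\begin{equation} \label{eq:Y}
Y \to A \times Y_0
\end{equation}
where $Y_0$ is the sphere~$S^{n+1}$ with three open disks removed.

\begin{lemma} \label{lem:beta}
There is a smooth map $\beta:Y \to \CC$, transverse to~$e$ and constant in the normal direction on a collar of~$\partial Y$, which is the inclusion on~$B$ and takes $E_1 \sqcup E_2$ into~$\NN$.
\end{lemma}

\begin{proof}
The homeomorphism~\eqref{eq:triv} identifies~$\CC$ with $A \times \CC_0$, where $\CC_0$ is the space of pairs of distinct points of~$S^n$.
It identifies the inclusion of~$B$ with the product of~$\id_A$ and a map from one boundary sphere of~$Y_0$ to~$\CC_0$.
The first projection $\CC_0 \to S^n$ is a homotopy equivalence, and this map has degree one.

On the second boundary sphere, take the map $p \mapsto (p,R(p))$, where $R$ is a small rotation without fixed points of the odd-dimensional sphere~$S^n$.
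It has degree one too.
On the third one, take a constant map close to the diagonal.
With the boundary orientation, the total degree is $1-1-0=0$.
By Hopf's theorem, these three maps extend to a continuous map $Y_0 \to \CC_0$.

Taking the product with~$\id_A$ gives a continuous map $Y \to \CC$.
Approximate it by a smooth map relative to~$B$, and make it constant in the normal direction on a collar.
By Lemmas~\ref{lem:diagonal} and~\ref{lem:B}, it is transverse to~$e$ on this collar.
A perturbation in the interior makes it transverse everywhere.
\end{proof}

Consider the fiber product
\begin{equation} \label{eq:Z}
Z = \{ (y,\gamma) \in Y \times \G \mid \beta(y)=e(\gamma) \}
\end{equation}
with the orientation induced by orientations of $Y$, $\G$ and~$\CC$.

\begin{proposition} \label{prop:Z}
The space~$Z$ is a compact stably parallelizable manifold of dimension $n+k+1$.
Its boundary consists of $A \times S^{n-1} \times S^1$ and four copies of~$E$.
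\end{proposition}

\begin{proof}
Compactness follows from the properness of~$e$.
By transversality,
\begin{equation} \label{eq:TZ}
TZ \oplus T\CC \simeq TY \oplus T\G
\end{equation}
where the bundles are pulled back to~$Z$.
The last three bundles are stably trivial.
The boundary is described by Lemma~\ref{lem:B} over~$B$, and by Lemma~\ref{lem:diagonal} over $E_1$ and~$E_2$.
\end{proof}

\section{Signature of fiberwise critical sets} \label{sec:signature}

We establish a vanishing criterion for the signature of the critical set of a family of functions.
This section is independent of the previous one, and homology is taken with rational coefficients.

\begin{definition} \label{def:gf}
Let $Y$ be a compact connected oriented manifold.
A \emph{generating family} over~$Y$ is a smooth oriented bundle $W \to Y$, whose fiber~$V$ is a compact $N$-manifold with boundary, together with a smooth function $f:W \to [0,c]$ such that
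\begin{enumerate}
\item the level~$f^{-1}(c)$ is the union of the boundaries of the fibers, and it contains no fiberwise critical point;
\item the pair~$(W,f)$ is a product over a collar of~$\partial Y$;
\item the fiberwise differential~$d_V f$ is transverse to the zero section of the vertical cotangent bundle.
\end{enumerate}
The \emph{critical set} $Z=\{ d_V f=0 \}$ is a compact manifold of the same dimension as~$Y$.
We orient it as the zero set of a section of an oriented bundle.
Up to a global sign, the projection $Z \to Y$ then has sign~$(-1)^{\ind(a)}$ at every point~$a$ which is a nondegenerate critical point of index~$\ind(a)$ in its fiber.

At a point of~$Z$ lying over~$y$, the differential of~$f$ is the pull-back of a covector in~$T_y^*Y$.
A \emph{boundary chord} is a pair~$(a,b)$ of distinct points of~$Z$, with $f(a) \geq f(b)$, which lie over the same point of~$\partial Y$ and define the same covector.
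\end{definition}

\begin{theorem} \label{theo:sign}
Let $(W,f)$ be a generating family over a simply connected manifold~$Y$ of dimension~$2h$, with $h$ even.
Suppose that
\begin{enumerate}[(i)]
\item $H_i(Y) \otimes H_j(V) \otimes H_l(V)=0$ whenever $i+j-l=h$; \label{s1}
\item for every boundary chord~$(a,b)$, both points are nondegenerate in their fiber, $f(a)>f(b)$ and $\ind(a)-\ind(b)>h$. \label{s2}
\end{enumerate}
Then $\sign(Z)=0$.
\end{theorem}

\begin{proof}
Consider the \emph{difference function}
\[
\Delta(a,b)=f(a)-f(b)
\]
on $W \times_Y W$.
This oriented manifold has dimension~$2\ell$, where $\ell=h+N$.
The involution $\tau(a,b)=(b,a)$ changes~$\Delta$ into~$-\Delta$.
The critical points of~$\Delta$ are the pairs of points of~$Z$ over the same point of~$Y$ which define the same covector.

The critical points on the diagonal form a copy of~$Z$.
In local coordinates with $a=w+u/2$ and $b=w-u/2$, we have
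\begin{equation} \label{eq:hess}
\Delta = \langle \xi,u \rangle + O(|u|^3), \qquad \mbox{where } \xi = d_V f(y,w).
\end{equation}
By transversality, $(u,\xi)$ are normal coordinates to~$Z$.
Thus, $Z$ is a Morse--Bott critical manifold of index~$N$.
Given a metric on the vertical tangent bundle, its negative bundle~$\nu_-$ can be taken to be $\{ \xi=-u \}$.
We orient~$\nu_-$ by the coordinate~$u$.
The bundle $\nu_+=\tau(\nu_-)=\{ \xi=u \}$ is then a positive bundle.

An off-diagonal critical point with $\Delta=0$ satisfies $2\ell+1$ equations in $2\ell$ variables.
By~\eqref{s2}, there is no such point over the collar of~$\partial Y$, and by~\eqref{eq:hess}, there is none near the diagonal.
By multijet transversality, a small perturbation of~$f$ away from the boundary removes all of them.
This does not change the diffeomorphism type of~$Z$.
Hence, we can choose $\epsilon>0$ such that $Z$ is the whole critical set of~$\Delta$ in $\{ |\Delta| \leq \epsilon \}$.

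\medskip

We now cut out a convenient domain.
Compose~$f$ with an increasing function which is the identity near $[0,\max_Z f]$.
In this way, we can assume that $c=6R$ and $f<R$ on~$Z$, for some $R>\epsilon$.
In each fiber, the set $\{ f \geq R \}$ is a collar $\partial V \times [R,6R]$.
Define
\[
X = \{ (a,b) \in W \times_Y W \mid |\Delta(a,b)| \leq R, \ f(a)+f(b) \leq 5R \}.
\]
This is a compact $\tau$-invariant manifold with corners, fibered over~$Y$.
Denote by~$X_t$ the level $\{ \Delta=t \}$ in~$X$.
The boundary of~$X$ consists of $X_{-R}$, $X_R$ and two \emph{side faces}.
The first one is $\Pi=\{ f(a)+f(b)=5R \}$.
Both $a$ and~$b$ lie in the collars there, so $\Pi$ is a product on which $\Delta$ is the projection to~$[-R,R]$.
The second one is the part~$X'$ of~$X$ lying over~$\partial Y$, near which $\Delta$ does not depend on the normal coordinate.
Thus, $\Delta$ admits a gradient-like vector field tangent to the side faces, and Morse theory applies as usual.

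We claim that
\begin{equation} \label{eq:van1}
H_\ell(X,X_{-R})=0.
\end{equation}
In a fiber over~$Y$, move $a$ and~$b$ along the collar so that $(f(a),f(b))$ travels on a straight line to $(\min(f(a),R),\min(f(b),R))$.
This retracts the fiber of~$X$ by deformation onto $\{ f \leq R \}^2 \simeq V \times V$.
The retraction takes the fiber of~$X_{-R}$, which is a copy of $\{ f \leq 2R \} \times \partial V$, to $V \times \partial V$ by a homotopy equivalence.
Therefore, the relative homology of the fiber in degree $N+r$ is
\[
H_{N+r}(V \times V,V \times \partial V) \simeq \bigoplus_{j-l=r} H_j(V) \otimes H^l(V).
\]
The claim follows from~\eqref{s1} and the Leray--Serre spectral sequence.

Split~$X$ into three pieces $X^-$, $X^0$ and~$X^+$, where $\Delta$ lies in $[-R,-\epsilon]$, $[-\epsilon,\epsilon]$ and~$[\epsilon,R]$, respectively.
Let $S=(\Pi \cup X') \cap X^+$ be the side boundary of~$X^+$.
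We also claim that
\begin{equation} \label{eq:van2}
H_{\ell-1}(S,S \cap X_R)=0.
\end{equation}
Since $\Pi$ is a product, we can replace~$S$ with $X' \cap X^+$, which has dimension $2\ell-1$.
The critical points of~$\Delta$ on this manifold are the boundary chords.
At such a point, the Hessian is negative definite on a vertical subspace of dimension
\[
\ind(a)+N-\ind(b)>\ell.
\]
After a $C^2$-small perturbation, the function~$-\Delta$ on $X' \cap X^+$ is a Morse function all of whose indices are less than $\ell-1$.
This proves~\eqref{eq:van2}.

\medskip

Let $H=H_\ell(X^0,X_{-\epsilon})$.
By Morse--Bott theory and the Thom isomorphism for~$\nu_-$, we have $H \simeq H_h(Z)$.
For $v,w \in H$, the class~$\tau w$ lies in $H_\ell(X^0,X_\epsilon)$, so the intersection number
\[
Q(v,w)=v \cdot \tau w
\]
is well defined.
If $v$ and~$w$ correspond to cycles $z$ and~$z'$ of~$Z$, then $v$ is the disk bundle of~$\nu_-$ over~$z$ and $\tau w$ is the disk bundle of~$\nu_+$ over~$z'$.
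These meet exactly along $z \cap z'$.
All the orientations are induced by those of~$Y$ and of the vertical tangent bundle through the coordinates~$(u,\xi)$.
Hence, $Q$ is the intersection form of~$Z$, up to a sign depending only on the dimensions.

Consider the connecting homomorphisms
\[
H_{\ell+1}(X^+,X_\epsilon) \xrightarrow{\ \partial_+\ } H \xrightarrow{\ \partial_-\ } H_{\ell-1}(X^-,X_{-R}).
\]
Their composite is zero.
Conversely, an element of~$\ker \partial_-$ lifts to the group $H_\ell(X^- \cup X^0,X_{-R})$.
By~\eqref{eq:van1}, this lift is the boundary of a class in $H_{\ell+1}(X,X^- \cup X^0)$.
Thus,
\[
I := {\rm im} \, \partial_+ = \ker \partial_-.
\]

For $u \in H_{\ell+1}(X^+,X_\epsilon)$ and $w \in H$, we have
\begin{equation} \label{eq:adjoint}
Q(\partial_+ u,w) = \pm \, u \cdot \tau \partial_- w
\end{equation}
where $\tau \partial_- w \in H_{\ell-1}(X^+,X_R)$.
Indeed, up to sign, both sides equal the intersection number in~$X_\epsilon$ of the boundaries of $u$ and~$\tau w$.
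This shows that $I \subset I^\perp$.

Now, let $w \in I^\perp$.
By Lefschetz duality, the intersection pairing between $H_{\ell+1}(X^+,X_\epsilon)$ and $H_{\ell-1}(X^+,X_R \cup S)$ is perfect.
By~\eqref{eq:adjoint}, the image of~$\tau \partial_- w$ in the latter group vanishes.
By~\eqref{eq:van2} and the exact sequence of the triple $(X^+,X_R \cup S,X_R)$, the class~$\tau \partial_- w$ itself vanishes.
That is, $w \in I$.

Therefore, $I=I^\perp$.
The subspace~$I$ contains the radical of~$Q$, and its image in the quotient by the radical is isotropic of half dimension.
Hence, the signature of~$Q$ is zero.
\end{proof}

\section{Broken geodesics and parallelizable coboundaries} \label{sec:broken}

In this section, we realize the manifold~$Z$ defined in~\eqref{eq:Z} as the critical set of a generating family, and we complete the proof of Theorem~\ref{theo:family}.

\medskip

We use broken geodesics as in~\cite[\S16]{milnor}.
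Since the square of a Finsler distance need not be smooth on the diagonal, we modify the energy slightly.
Fix $\rho>0$ less than the injectivity radius of every fiber of~$E$, and an integer $r \geq 2$ with $2\pi/r<\rho$.
Choose $\delta>0$ such that the connected compact set $\G_\delta=SE \times [\delta,2\pi-\delta]$ contains $e^{-1}(\beta(Y))$.
Then choose $\eta>0$ such that $e(\G_\delta)$, and so $\beta(Y)$, lies in
\[
\CC_\eta = \{ (p,q) \in \CC \mid d(p,q)>r\eta \}.
\]
Note that $\eta<2\pi/r$.
Let $\chi:[0,\rho) \to [0,\infty)$ be a smooth function which vanishes on~$[0,\eta]$, satisfies $\chi''>0$ on~$(\eta,\rho)$, and tends to infinity at~$\rho$.

Consider the sequences $(p_0,\dots,p_r)$ of points in one fiber of~$E$ such that $(p_0,p_r) \in \CC_\eta$ and $d_i:=d(p_{i-1},p_i)<\rho$ for every~$i$.
Define the smooth function
\[
f(p_0,\dots,p_r) = \sum_{i=1}^r \chi(d_i).
\]
Let $c=r \, \chi(2\pi/r)$, and let $W \to Y$ be the pull-back by~$\beta$ of the proper map $\{ f \leq c \} \to \CC_\eta$ given by the endpoints.

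\begin{lemma} \label{lem:gf}
The pair~$(W,f)$ is a generating family over~$Y$ whose critical set is~$Z$, with the same orientation up to a global sign.
The index and the nullity of a fiberwise critical point are those of the corresponding geodesic segment.
\end{lemma}

\begin{proof}
Let $v_i^-$ and~$v_i^+$ be the incoming and outgoing unit vectors of the broken geodesic at~$p_i$.
By the first variation formula,
\begin{equation} \label{eq:first}
\frac{\partial f}{\partial p_i} = \chi'(d_i) \, \LL(v_i^-) - \chi'(d_{i+1}) \, \LL(v_i^+)
\end{equation}
where a term is omitted if the corresponding step is absent or has length at most~$\eta$.
At least one step is longer than~$\eta$, and $\chi'$ is positive and increasing on~$(\eta,\rho)$.
Thus, the fiberwise critical points are the unbroken geodesics cut into $r$ equal parts.
A geodesic of length~$t$ has critical value $r \, \chi(t/r)$, which is at most~$c$ if and only if $t \leq 2\pi$.
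The case $t=2\pi$ does not occur, since $p_0 \neq p_r$.
Therefore, $c$ is a regular value on every fiber.
By Ehresmann's theorem, $\{ f \leq c \} \to \CC_\eta$ is a bundle.
Its fiberwise critical set is~$e^{-1}(\CC_\eta)$.

At a critical point, the derivative of~\eqref{eq:first} with respect to~$p_{i+1}$ is invertible, as one sees in geodesic polar coordinates at~$p_i$.
The linearized critical equations are triangular in $p_2,\dots,p_r$, hence of maximal rank.
So the fiberwise differential is transverse to zero over~$\CC_\eta$.
This remains true after pulling back by~$\beta$, which is transverse to~$e$.
The orientation of~$e^{-1}(\CC_\eta)$ as a zero set agrees with that of~$\G$ up to a sign, which is constant on the connected set~$\G_\delta$.
This gives the statement about orientations.

Finally, the fiberwise Hessian at a geodesic of length~$t$ is
\[
\chi'(t/r) \, {\rm Hess} \Big( \sum_i d_i \Big) + \chi''(t/r) \sum_i (D d_i)^2.
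\]
The variations tangent to the geodesic lie in the kernel of the first term, and the second term is positive definite on them.
The normal variations lie in the kernel of the second term, and the first term restricts to a positive multiple of the index form on normal broken Jacobi fields.
Hence the result.
\end{proof}

\begin{proposition} \label{prop:sign}
The four copies of~$E$ in~$\partial Z$ have the same orientation.
If $n+k \equiv 3 \bmod 4$, then $\sign(Z)=0$.
\end{proposition}

\begin{proof}
Over a pair in~$\NN$, the function~$f$ has exactly two critical points.
They are nondegenerate, of indices $0$ and~$n-1$.
Both indices are even, which implies the first assertion.
It also follows that the fiber~$V$ is homotopy equivalent to~$S^{n-1}$.

Suppose that $n+k \equiv 3 \bmod 4$.
Then $k$ is even, so $k \leq n-5$ and $Y$ is simply connected by~\eqref{eq:Y}.
The even integer $h=(n+k+1)/2$ satisfies
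\begin{equation} \label{eq:h}
k+3 \leq h \leq n-2.
\end{equation}
Let us check the assumptions of Theorem~\ref{theo:sign}.

By~\eqref{eq:Y}, the homology of~$Y$ lies in degrees $0$, $k$, $n$ and~$n+k$.
Adding $0$ or~$\pm(n-1)$ to one of these gives an integer which is at most $k+1$ or at least $n-1$.
By~\eqref{eq:h}, the condition~\eqref{s1} holds.

Over~$B_1$, the endpoint~$p_r$ moves freely in its fiber.
By~\eqref{eq:first}, the derivative of~$f$ with respect to~$p_r$ at a segment~$\gamma$ of length~$t$ is $\chi'(t/r) \, \LL(\gamma'(t))$.
This covector determines $t$ and~$\gamma'(t)$, hence the segment.
So there is no boundary chord over~$B_1$.
The same holds over~$B_2$, using~$p_0$.
The rest of~$\partial Y$ is mapped into~$\NN$.
There, a boundary chord can only be formed by the long and the short segments, in this order.
Their critical values are distinct, and their indices differ by $n-1>h$.
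Thus, the condition~\eqref{s2} holds too.
\end{proof}

It remains to simplify the boundary of~$Z$.

\begin{proof}[Proof of Theorem~\ref{theo:family}]
Fix a stable framing of~$Z$ compatible with its orientation.
We use the following operation.
Suppose that a boundary component has the form $(\partial K \times S^l) \# \Sigma'$, where $\Sigma'$ is a homotopy sphere and $K$ is a compact stably parallelizable manifold with connected boundary of dimension less than~$l$.
Attach $K \times D^l$ along $\partial K \times D^l \subset \partial K \times S^l$ by the map
\[
(z,w) \mapsto (z,g(z)w)
\]
where $g:\partial K \to SO(l)$.
Since $[\partial K,SO(l)] \to [\partial K,SO]$ is onto, we can choose~$g$ so that the stable framing extends.
The same formula defines a diffeomorphism of $\partial K \times S^l$.
Hence, the new boundary component is $\partial(K \times D^l) \# \Sigma'$, whatever the choice of~$g$.

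First, apply this operation with $K=A \times D^2$ and $l=n-1$.
It replaces $A \times S^1 \times S^{n-1}$ with $A \times S^n$.
Then, if $k \geq 1$, apply it with $K=D^{k+1}$ and $l=n$ to each of the five boundary components, \cf~\eqref{eq:E}.
By Proposition~\ref{prop:sign}, the boundary now consists of the standard sphere~$S^{n+k}$ and four equally oriented copies of~$\Sigma$.
Join these components by one-handles.

We obtain a stably parallelizable manifold with boundary~$\pm 4\Sigma$.
All the handles added to~$Z$ have index at most $k+2$.
When $n+k \equiv 3 \bmod 4$, this is less than~$h$ by~\eqref{eq:h}, so the intersection form is unchanged and the signature is still zero.
Finally, discard the closed components, whose signature vanishes as they are stably parallelizable.
The remaining manifold is connected with nonempty boundary, hence parallelizable.
\end{proof}

\section{Exotic spheres and spaces of Zoll metrics}

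We now derive the two main theorems.
The last assertion of Theorem~\ref{theo:exotic} requires the Eells--Kuiper invariant, which we briefly review.

\medskip

Let $n=4j-1 \geq 7$.
Set $a_j=1$ for $j$ even and $a_j=2$ for $j$ odd.
The invariant $\mu \in \Q/\Z$ of~\cite{EK} is defined for spin rational homology $n$-spheres which bound a spin manifold.
It is a rational combination of the signature and the decomposable Pontryagin numbers of a spin coboundary.
It is additive under disjoint union and connected sum.
Its restriction to the cyclic group~$bP_{4j}$ has image of order $a_j \, 2^{2j-2}(2^{2j-1}-1)$ and kernel of odd order, \cf~\cite{EK,KM}.

For the two spin structures of the real projective space,
\begin{equation} \label{eq:muRP}
\mu(\RP^{4j-1}) = \pm \frac{1}{a_j \, 2^{2j+1}}.
\end{equation}
Indeed, Donnelly's formula~\cite{donnelly} expresses~$\mu$ in terms of eta invariants and Pontryagin forms.
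On the round projective space, the Pontryagin forms, the harmonic spinors and the eta invariant of the signature operator all vanish.
The formula reduces to $\mu=\pm \eta_D/2a_j$, where $\eta_D=\pm 2^{-2j}$ is the eta invariant of the Dirac operator, \cf~\cite{bar}.

\begin{proof}[Proof of Theorem~\ref{theo:exotic}]
Rescale the metric and apply Theorem~\ref{theo:family} with $k=0$.
Combined with Theorem~\ref{theo:KM}.\eqref{k2}--\eqref{k3}, this gives the first assertion.

Suppose now that the metric is reversible and that $[M] \in bP_{n+1}$.
By Theorem~\ref{theo:KM}.\eqref{k2}, we can assume that $n=4j-1$.
The free involution
\[
\iota(v,t)=(-v,2\pi-t)
\]
of~$\G$ exchanges the two arcs of a closed geodesic with given endpoints, so $e \circ \iota=e$.
The quotient~$\G/\iota$ is the total space of the tautological line bundle~$L$ over the projectivized tangent bundle of~$M$.
Its tangent bundle is stably isomorphic to $TM \oplus (TM \otimes L) \oplus L$, hence to~$4jL$.
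In particular, $\iota$ preserves the orientations of $\G$ and~$Z$.
As in~\eqref{eq:TZ}, the tangent bundle of $\bar{Z}=Z/\iota$ is stably isomorphic to~$4jL$.
Thus, $\bar{Z}$ is spin and its rational Pontryagin classes vanish.

The boundary of~$\bar{Z}$ consists of two equally oriented copies of~$M$ and of $C=e^{-1}(B)/\iota$.
Each of $e^{-1}(B_1)/\iota$ and $e^{-1}(B_2)/\iota$ is a copy of
\[
P=(S^{n-1} \times [-1,1])/\pm
\]
that is, of~$\RP^n$ with an open disk removed.
By the proof of Lemma~\ref{lem:B}, these two copies are glued by a diffeomorphism isotopic to the identity.
Therefore, $C$ is the double of~$P$, which is a connected sum of two projective spaces.

The double covering $e^{-1}(B) \to C$ extends over $P \times [0,1]$.
Glue this manifold to~$\bar{Z}$ along~$C$, and cone off the two copies of~$M$.
The result is a closed oriented piecewise linear manifold, with a double covering obtained from~$Z$ by adding $S^{n-1} \times D^2$ and four cones.
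The added pieces have no rational homology in the middle degree.
By Novikov additivity and the multiplicativity of the signature under finite coverings,
\[
2 \, \sign(\bar{Z})=\sign(Z)=0.
\]

It follows that $\mu(\partial \bar{Z})=0$.
By~\eqref{eq:muRP}, we obtain
\[
2 \, \mu(M) = \pm \mu(C) \in \left\{ 0, \pm \frac{1}{a_j \, 2^{2j}} \right\}.
\]
We already know that $4[M]=0$, so $2\mu(M)$ has order at most two.
Hence, $2\mu(M)=0$.
The class~$2[M]$ has order at most two and lies in the kernel of~$\mu$ on~$bP_{4j}$, which has odd order.
So it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:components}]
The components and loops exhibited below are represented by round metrics.
Thus, it is enough to distinguish them in the largest space, and we let~$\ZZ$ denote the space of all Zoll Finsler metrics.

Let $\phi \in \pi_{k-1}\Diff_\partial(D^n)$ with $1 \leq k \leq n-4$.
Suppose that the map $S^{k-1} \to \ZZ(S^n)$ taking~$s$ to~$\phi_s^*g_0$ extends continuously to~$D^k$.
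By Proposition~\ref{prop:smooth}, it has a smooth extension which is constant along the radii near the boundary.
Use this extension over one hemisphere of~$S^k$ and the metric~$g_0$ over the other.
This defines a smooth family of Zoll metrics on the fibers of the bundle with clutching class~$\phi$.
By Theorems~\ref{theo:family} and~\ref{theo:KM},
\begin{equation} \label{eq:kernel}
4 \, \Sigma_\phi=0 \quad \mbox{provided that } n+k \not\equiv 1 \bmod 4.
\end{equation}

Take $k=1$.
By Proposition~\ref{prop:smooth}, the connected components of~$\ZZ$ are path-connected.
If $\phi^*g_0$ and~$\psi^*g_0$ lie in the same component, then so do $(\phi\psi^{-1})^*g_0$ and~$g_0$.
By~\eqref{eq:kernel}, this implies $4\Sigma_\phi=4\Sigma_\psi$.
The bound for~$S^n$ in~\eqref{z1} now follows from Theorem~\ref{theo:KM}.\eqref{k4}.

Next, let $\phi$ and~$\psi$ act on~$\RP^n$ through a small embedded disk.
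Along a path of Zoll metrics starting at a round metric, the geodesics remain noncontractible.
Such a path therefore lifts to a path in~$\ZZ(S^n)$.
A lift of~$\phi$ is the product of~$\phi$ and its conjugate by the antipodal map.
Since $n$ is odd, this lift is isotopic to~$\phi^2$.
Hence, if $\phi^*g_0$ and~$\psi^*g_0$ lie in the same component of~$\ZZ(\RP^n)$, then $8\Sigma_\phi=8\Sigma_\psi$.
This completes the proof of~\eqref{z1}, and \eqref{z2} follows from Theorem~\ref{theo:KM}.\eqref{k5}.

Finally, take $k=2$, with $n \geq 9$ and $n \equiv 1 \bmod 4$.
By~\eqref{eq:kernel}, the map $\phi \mapsto 4\Sigma_\phi$ factors through the image of $\pi_1\Diff_\partial(D^n)$ in $\pi_1(\ZZ(S^n),g_0)$.
It is onto~$4\,\Theta_{n+2}$ by Theorem~\ref{theo:KM}.\eqref{k4}.
This group is nontrivial, since $bP_{n+3}$ is cyclic of order greater than four.
Hence~\eqref{z3}.
\end{proof}

\section{Appendix}

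This appendix explains how to replace a continuous family of Zoll Finsler metrics with a smooth one.
The argument rests on the conjugacy of nearby periodic geodesic flows, which is due to Weinstein~\cite{wein}.

\medskip

Let $M$ be a closed manifold, and let $\ZZ$ be the space of all Zoll Finsler metrics on~$M$ with a fixed geodesic length.

\begin{proposition} \label{prop:smooth}
The path components of~$\ZZ$ are open.
For every continuous map $D^k \to \ZZ$ which is smooth near~$\partial D^k$, there is a smooth map $D^k \to \ZZ$ which agrees with it near~$\partial D^k$.
\end{proposition}

\begin{proof}
We first construct a path $\Gamma(F,F',t)$, $0 \leq t \leq 1$, in~$\ZZ$ from $F$ to~$F'$, for all pairs~$(F,F')$ in a neighborhood of the diagonal.
It will be continuous in its arguments, smooth on smooth families, and constant when $F=F'$.

Finsler metrics correspond to an open set of contact forms defining the canonical contact structure on the sphere bundle of~$T^*M$.
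Their geodesic flows correspond to the Reeb flows.
Let $\alpha$ and~$\alpha'$ be the forms of $F$ and~$F'$, and let $\varphi$ and~$\varphi'$ be the circle actions given by their Reeb flows.

Average a fixed Riemannian metric on the sphere bundle over~$\varphi'$.
Let $u(z)$ be the center of mass of the small loop $\theta \mapsto \varphi'_{-\theta} \varphi_\theta(z)$ for the averaged metric.
Then $u$ is a diffeomorphism close to the identity which conjugates~$\varphi$ to~$\varphi'$, \cf~\cite{GK}.
The segment from~$\alpha$ to~$u^*\alpha'$ consists of contact forms with the same Reeb vector field.
Moser's method along this segment gives a diffeomorphism~$w$ with $w^*u^*\alpha'=\alpha$.
Thus, $\psi=u \circ w$ is a contactomorphism close to the identity, with $\psi_*\alpha=\alpha'$.

Join the identity to~$\psi$ by diffeomorphisms~$\psi_t$, moving each point along a short geodesic of the fixed metric.
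Gray's method along the segment from~$\alpha$ to~$\psi_t^*\alpha$ gives a diffeomorphism~$w_t$ such that $\psi_t \circ w_t$ is a contactomorphism.
Moreover, $w_0=w_1=\id$, since the contact structure is constant along the segment in these two cases.
The forms $(\psi_t \circ w_t)_*\alpha$ join~$\alpha$ to~$\alpha'$, and their Reeb flows are conjugate to~$\varphi$.
They are close to~$\alpha$, so they come from Finsler metrics whose geodesics are still embedded.
This defines~$\Gamma$, and each step has the required dependence on~$(F,F')$.
The first assertion follows.

Now, let $(F_s)_{s \in D^k}$ be a continuous family which is smooth outside a compact subset of the open disk.
Cover this subset by finitely many small balls with centers~$s_i$, so that the doubled balls lie in the open disk and their multiplicity is bounded in terms of~$k$.
Let $\lambda_i:D^k \to [0,1]$ be a smooth function supported in the $i$th doubled ball and equal to one on the $i$th ball.
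For each~$i$ in turn, replace~$F_s$ with $\Gamma(F_s,F_{s_i},\lambda_i(s))$ on the doubled ball, where $F_{s_i}$ is taken from the original family.
Each metric is modified a bounded number of times, so these operations are well defined when the balls are small enough.
The $i$th operation makes the family smooth on the $i$th ball and preserves smoothness wherever it already holds.
The final family is therefore smooth.
\end{proof}

\end{document}
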